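\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.4cm]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\cG}{\mathcal G}
\newcommand{\IG}{\Irr_{0,\cG}}
\newcommand{\kG}{k_{0,\cG}}
\newcommand{\nor}{\trianglelefteq}
\newcommand{\tG}{\widetilde G}
\newcommand{\tbG}{\widetilde{\mathbf G}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tD}{\widetilde D}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\tb}{\widetilde b}

\title[Characters and the generation of defect groups]{Galois-Fixed Characters and the Generation of Defect Groups}
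\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a $p$-block of a finite group with defect group $D$. We prove that $|D:\Phi(D)|$ is bounded by a function of the number of almost $p$-rational height zero characters in $B$. This settles the Galois form of Brauer's Problem 21 for all blocks and all primes, and confirms a prediction of the Alperin--McKay--Navarro conjecture.
\end{abstract}
\maketitle

\section{Introduction}

Several recent theorems recover the number of generators of a Sylow $p$-subgroup by counting Galois-fixed characters in the principal block. Rizo, Schaeffer Fry and Vallejo \cite{RSV} detect cyclic Sylow subgroups in this way for $p=2,3$, and \cite{NRSV} detects $2$-generated Sylow $2$-subgroups. Ketchum \cite{Ket} detects $2$-generated Sylow $3$-subgroups of almost simple groups, and one implication is extended to all finite groups in \cite{KMRS}. These results concern particular small values of the count. What an arbitrary value says about an arbitrary block is a form of Brauer's Problem 21, which asks whether the order of a defect group of a block $B$ is bounded in terms of $k(B)=|\Irr(B)|$. That problem was solved for $p$-solvable groups by K\"ulshammer \cite{Kul}, for $p=2$ by \cite{KR} and \cite{Ruh}, for principal blocks by Moret\'o, Rizo and Schaeffer Fry \cite{MRS}, and recently in general by Fan \cite{Fan}. Its Galois form, for which we credit \cite{MRS}, retains only the Galois-fixed characters of height zero and asks for a bound on the Frattini quotient.

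Let $\cG\le\operatorname{Gal}(\mathbb Q^{\rm ab}/\mathbb Q)$ consist of the automorphisms that fix the $p$th roots of unity and all roots of unity of order prime to $p$. The $\cG$-fixed characters are called \emph{almost $p$-rational} \cite{HMM}. We write $\IG(B)$ for the set of those of height zero in $B$, and $\kG(B)$ for their number.

\begin{thmA}
There is a function $f\colon\mathbb N\to\mathbb N$ such that, for every prime $p$ and every $p$-block $B$ of a finite group with defect group $D$,
\[|D:\Phi(D)|\le f(\kG(B)).\]
\end{thmA}

The automorphism $\sigma$ of \cite{RSV,Ket}, which raises $p$-power roots of unity to the power $1+p$, lies in $\cG$. So the same bound holds with $\sigma$-fixed characters. One cannot bound $|D|$ itself, since every nontrivial cyclic $p$-group has exactly $p$ almost $p$-rational characters. If $D$ has exponent $p^e$, then counting subsections gives $e<k(B)$. Hence Theorem A and the solution of the restricted Burnside problem imply Brauer's Problem 21, although, unlike \cite{Fan}, we give no explicit bound. Theorem A would follow from the blockwise Isaacs--Navarro conjecture \cite[Conjecture D]{IN}; see \cite{RS} for the block-free version and \cite{Chen} for a reduction theorem. We know of no earlier proof for arbitrary blocks at any prime, including $p=2$.

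For simple groups we follow the idea of \cite{Ket}, which builds on \cite{GRSV}. One writes the relevant $p$-subgroup in terms of wreath products and compares its generators with orbits of Galois-fixed characters. The orbits come from unipotent characters and from Lusztig series of elements of order $p$. Outside the principal block, degrees may be divisible by $p$, so determinants no longer provide Galois-fixed extensions. Lemma \ref{pairing} replaces that tool. The proof uses the classification of finite simple groups. It also uses the blockwise Alperin weight conjecture, proved in the preprint \cite{OAI}, but only in Lemma \ref{abelian} and only to make $f$ independent of $p$.

Section 2 contains the general lemmas, states the result needed on quasisimple groups, and proves its first cases. Section 3 treats the defining characteristic and bounds the number of generators in classical groups. Section 4 constructs the characters of classical groups, and Section 5 proves Theorem A.

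\section{Preliminaries and initial results}

\noindent\textbf{Notes on notation:} Blocks are $p$-blocks, and we follow \cite{Nav98}. Congruences of algebraic integers are taken modulo a fixed maximal ideal containing $p$. The group $\cG$ acts on the characters of a finite group through a $p$-group, and it fixes every block.

Let $N\nor G$ and let $B$, with defect group $D$, cover a $G$-invariant block $b$ of $N$. Then $D\cap N$ is a defect group of $b$. If $G/N$ is a $p$-group, then $B$ is the only block covering $b$, we have $G=DN$, and the members of $\Irr_0(B)$ restrict to members of $\Irr_0(b)$. A \emph{defect element} of $B$ is a $p$-regular element $g$ such that $D\in\Syl_p(C_G(g))$ and the central character of $B$ is nonzero on the class sum of $g$. Such elements exist \cite[Chapter 4]{Nav98}.

If $K/N$ is a $p$-group, we call $\theta\in\Irr(N)$ \emph{$K$-good} if it has a $\cG$-fixed extension to $K$.

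\begin{lemma}\label{fixed}
\textup{(a)} Let $B$ be a block of $G$ with defect group $D$, and let a $p$-group $Y$ permute $\Irr(B)$, preserving degrees. If $\psi\in\mathbb Z\Irr(B)$ is $Y$-fixed and $\psi(1)_p=|G:D|_p$, then $\psi$ has a $Y$-fixed constituent of height zero.

\textup{(b)} Let $K/N$ be a $p$-group and let $\theta\in\Irr(N)$ be $K\times\cG$-fixed. If $p\nmid[\alpha_N,\theta]$ for some $\cG$-fixed character $\alpha$ of $K$, then $\theta$ is $K$-good.
\end{lemma}
\begin{proof}
In (a), nontrivial orbits and characters of positive height contribute multiples of $p|G:D|_p$ to $\psi(1)$. In (b), apply the same argument to $[\alpha_N,\theta]=\sum_{\chi\in\Irr(K|\theta)}[\alpha,\chi]\chi(1)/\theta(1)$.
\end{proof}

\begin{lemma}\label{induce}
Let $\beta$ be a block of $H\le G$ such that $B=\beta^G$ has the same defect as $\beta$. Then every $\zeta\in\IG(\beta)$ lies under a member of $\IG(B)$. If $D$ is a defect group of any block $B$, then every $\lambda\in\Irr(D/\Phi(D))$ lies under a member of $\IG(B)$.
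\end{lemma}
\begin{proof}
The degree of the $B$-component of $\zeta^G$ has the same $p$-part as $\zeta^G(1)$ by \cite[Corollary 6.4]{Nav98}, so Lemma \ref{fixed}(a) applies. For the second claim take $H=DC_G(D)$ and a root $\beta$ of $B$. By \cite[Theorem 9.12]{Nav98}, $\beta$ has a unique character over $\lambda$, and this character has height zero.
\end{proof}

The next two lemmas are Galois versions of results of Murai \cite{Mur94,Mur96}.

\begin{lemma}\label{contains}
Suppose that $K\nor G$ contains a defect group of $B$. Let $\chi\in\Irr(B)$ lie over $\vartheta\in\Irr(K)$. Then $\chi(1)_p=|G:K|_p\,\vartheta(1)_p$. If $\vartheta$ is $\cG$-fixed, then so is $\chi$.
\end{lemma}
\begin{proof}
Let $R/K\in\Syl_p(G/K)$. A lattice affording $\chi$ is relatively $K$-projective, so its restriction to $R$ is induced from $K$ by Green's indecomposability theorem. Thus $|R:K|$ divides $\chi(1)/\vartheta(1)$, which in turn divides $|G:K|$.

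If $\chi(g)\ne0$, then $J=K\langle g\rangle$ has $J/K$ cyclic of order prime to $p$. A conjugate of $\vartheta$ has a $p'$-number of extensions to its stabilizer in $J$, so $\cG$ fixes one of them. The others differ from it by linear characters of $p'$-order. Hence $\cG$ fixes every constituent of $\chi_J$, and so it fixes $\chi(g)$.
\end{proof}

\begin{lemma}\label{normal}
Let $B$, with defect group $D$, cover a $G$-invariant block $b$ of $N\nor G$. Let $R/N\in\Syl_p(G/N)$ with $D\le R$.
\begin{enumerate}
\item[(a)] Every $DN$-good $\theta\in\Irr_0(b)$ lies under a member of $\IG(B)$.
\item[(b)] Some $\theta\in\Irr_0(b)$ is $R$-good.
\item[(c)] For any such $\theta$ there is a group $\widehat G$, having a central $p'$-subgroup of index at most $|G:N|$, and a block $\widehat B$ of $\widehat G$ with defect groups isomorphic to $DN/N$, such that $\kG(\widehat B)\le|\IG(B)\cap\Irr(G|\theta)|$.
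\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $K=DN$. Let $\beta$ be the block of $N_G(K)$ with defect group $D$ and $\beta^G=B$. It covers $b$, and hence the unique block of $K$ over $b$. So some $\zeta\in\Irr(\beta)$ lies over a given $\cG$-fixed extension of $\theta$ to $K$. Lemma \ref{contains} gives $\zeta\in\IG(\beta)$, and Lemma \ref{induce} applies.

(b) Apply Lemma \ref{induce} to the block of $R$ covering $b$, and restrict to $N$.

(c) Put $T=G_\theta$. As $\theta$ extends to $R$, its cohomology class on $T/N$ has $p'$-order. So there is a central extension $\widehat G$ of $T/N$ by a $p'$-group such that $\theta$ has an extension $\widetilde\theta$ to $\widetilde T=T\times_{T/N}\widehat G$. We regard $R$ as a subgroup of $\widetilde T$.

Write $\widetilde\theta_R=\vartheta\mu$ with $\vartheta$ a $\cG$-fixed extension of $\theta$ and $\mu$ a linear character of $R/N$. For $\tau\in\cG$ we have $\widetilde\theta^\tau=\widetilde\theta\alpha_\tau$, where $\alpha_\tau$ is a linear character of $\widehat G$ of $p$-power order, and $\mu^\tau=\mu(\alpha_\tau)_R$. Transfer $\mu$ to $\widehat G$ and take the $|\widetilde T:R|$th root of $p$-power order. This gives a linear character $\nu$ with $\nu^\tau=\nu\alpha_\tau$. Replacing $\widetilde\theta$ by $\widetilde\theta\nu^{-1}$, we may assume that $\widetilde\theta$ is $\cG$-fixed.

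By (a), some $\chi\in\Irr_0(B)$ lies over $\theta$. Write its Clifford correspondent as $\widetilde\theta\eta_0$ with $\eta_0\in\Irr(\widehat G)$. Let $\beta$ and $\widehat B$ be the blocks of $\widetilde\theta\eta_0$ and $\eta_0$. Then $\beta^G=B$, and a defect group $D_1$ of $\beta$ is $G$-conjugate to $D$. For $g\in\widetilde T$, $J/N=C_{\widehat G}(gN)$ and $\eta\in\Irr(\widehat G)$, the values of central characters on class sums satisfy
\[\omega_{\widetilde\theta\eta}(g^{\widetilde T})=\omega_{\widetilde\theta_J}(g^J)\,\omega_\eta((gN)^{\widehat G}).\]
Hence $\widetilde\theta\eta\in\Irr(\beta)$ for every $\eta\in\Irr(\widehat B)$.

Now let $g$ be a defect element of $\beta$, centralized by $D_1$, and take $\eta=\eta_0$. Neither factor on the right is congruent to $0$. The first gives $|J:C_{\widetilde T}(g)|_p\le\theta(1)_p$, so $D_1N/N\in\Syl_p(J/N)$. The second then shows that $D_1N/N$ contains a defect group of $\widehat B$. Equality holds, since $|\widehat G|_p/\eta_0(1)_p=|D_1N/N|$. Thus $\eta\mapsto(\widetilde\theta\eta)^G$ maps $\IG(\widehat B)$ injectively into $\IG(B)$.
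\end{proof}

Part (a) of the following lemma refines the familiar congruence for the sum of the squares of the degrees in a block (compare \cite{RSV}).

\begin{lemma}\label{pairing}
Let $K/N$ be a $p$-group and $b$ a $K$-invariant block of $N$. Let $D$ be a defect group of the block of $K$ covering $b$, and put $Q=D\cap N$. For $\theta\in\Irr(b)$ write $d_\theta=\theta(1)/|N:Q|_p$.
\begin{enumerate}
\item[(a)] If $Q\not\le\Phi(D)$, then $p$ divides $\sum d_\theta^2$, the sum being over the $K$-good $\theta\in\Irr_0(b)$.
\item[(b)] If $Q$ has a complement in $D$, then every $K\times\cG$-fixed $\theta\in\Irr_0(b)$ is $K$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g\in N$ be a defect element of the block of $K$. Since $g^K=g^N$, there is $\gamma\not\equiv0$ with $\theta(g)\equiv\gamma d_\theta$ for all $\theta\in\Irr(b)$. For $\lambda\in\Irr(Q)$ put
\[a(\theta,\lambda)=\frac1{|Q|}\sum_{u\in Q}\theta(ug)\overline{\lambda(u)}=\sum_{\nu\in\Irr(\langle g\rangle)}[\theta_{Q\times\langle g\rangle},\lambda\times\nu]\,\nu(g).\]
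This pairing is invariant under $D\times\cG$. Let $\mathcal A$ and $\mathcal L$ be the sets of $D\times\cG$-fixed members of $\Irr_0(b)$ and of $\Irr(Q/Q')$, respectively.

We have $\theta(g)=\sum_\lambda\lambda(1)a(\theta,\lambda)$. For linear $\lambda$, block orthogonality shows that $\sum_{\theta\in\Irr(b)} d_\theta a(\theta,\lambda)$ equals $|N|_{p'}$ times the coefficient of $g^{-1}$ in the block idempotent of $b$. Call this $p$-integral constant $a_0$. Discarding nontrivial orbits and multiples of $p$, we get
\begin{equation}\label{sums}
\sum_{\lambda\in\mathcal L}a(\theta,\lambda)\equiv\gamma d_\theta\quad(\theta\in\mathcal A),\qquad
\sum_{\theta\in\mathcal A}d_\theta a(\theta,\lambda)\equiv a_0\quad(\lambda\in\mathcal L).
\end{equation}

Suppose that $\theta\in\mathcal A$, $\lambda\in\mathcal L$ and $a(\theta,\lambda)\not\equiv0$. We claim that $\theta$ is $K$-good if and only if $\lambda$ is $D$-good. Choose $\nu$ with $p\nmid[\theta_{Q\times\langle g\rangle},\lambda\times\nu]$. Given a $\cG$-fixed extension of $\theta$, restrict it to $D\times\langle g\rangle$. Given a $\cG$-fixed extension $\widehat\lambda$ of $\lambda$, form $(\widehat\lambda\times\nu)^K$, whose restriction to $N$ is $(\lambda\times\nu)^N$. In either case Lemma \ref{fixed}(b) proves the claim.

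In (b) every $\lambda\in\mathcal L$ is $D$-good, so the first congruence in \eqref{sums} gives the result. In general there are $|Q\Phi(D):\Phi(D)|$ good members of $\mathcal L$. Sum $d_\theta a(\theta,\lambda)$ over the pairs in which both characters are good. The claim and \eqref{sums} give $\gamma\sum d_\theta^2\equiv|Q\Phi(D):\Phi(D)|\,a_0$, which proves (a).
\end{proof}

\begin{lemma}\label{local}
There is a nondecreasing function $f_0$ with the following property. If a block has a normal defect group $D$ and exactly $n$ characters with $\Phi(D)$ in their kernel, then $|D:\Phi(D)|\le f_0(n)$. These $n$ characters are $\cG$-fixed and have height zero.
\end{lemma}
\begin{proof}
The block dominates a block with normal defect group $D/\Phi(D)$ by \cite[Theorem 9.9(b)]{Nav98}. For blocks with normal defect group, the order of the defect group is bounded in terms of the number of characters \cite{Kul,KR}. The last claim is Lemma \ref{contains}.
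\end{proof}

The next argument resembles the proof of \cite[Theorem B]{KMRS}, but it needs no hypothesis on the quotient.

\begin{lemma}\label{psubgroup}
Let $U\nor G$ be an elementary abelian $p$-group and let $B$ be a block of $G$ with defect group $D$. Then $|D:\Phi(D)|$ is bounded in terms of $\kG(B)$ and $|D:U\Phi(D)|$.
\end{lemma}
\begin{proof}
By Lemma \ref{local} we may assume that $U<D$, so that $p\le|D:U\Phi(D)|$. Let $H=N_G(D)$. Let $\mathcal X$ be the set of characters in the Brauer correspondent of $B$ with $\Phi(D)$ in their kernel. It suffices to bound $|\mathcal X|$.

Given $\psi\in\mathcal X$, choose $\mu\in\Irr(U)$ under $\psi$. It is $D$-invariant. Write $\psi=\psi_\mu^H$ with $\psi_\mu\in\Irr(H_\mu|\mu)$, and use bars for quotients by $\ker\mu$. The block $\beta$ of $\overline{H_\mu}=N_{\overline{G_\mu}}(\overline D)$ containing $\psi_\mu$ has defect group $\overline D$. By Lemmas \ref{contains} and \ref{induce}, there is $\xi\in\IG(\beta^{\overline{G_\mu}})$ over $\psi_\mu$. Block induction is compatible with inflation, as one sees on central characters. By transitivity of block induction, the irreducible character $\chi=\xi^G$ lies in $B$. Its degree shows that $\chi\in\IG(B)$.

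The character $\chi$ determines the pair consisting of $\mu$ and $\beta^{\overline{G_\mu}}$ up to $G$-conjugacy. By conjugacy of defect groups and Brauer's first main theorem, it determines $(\mu,\beta)$ up to $H$-conjugacy. Put $V=\overline D/\Phi(\overline D)$. A root of $\beta$ has $|V|$ characters trivial on $\Phi(\overline D)$, and the inertial quotient embeds in $\Aut(V)$. So $\beta$ has at most $|V||\Aut(V)|$ such characters. This bounds the fibres of $\psi\mapsto\chi$, because $|V|\le p|D:U\Phi(D)|$.
\end{proof}

\begin{lemma}\label{abelian}
If $p$ is odd and $B$ has an abelian defect group $D$, then $|D:\Phi(D)|\le f_0(\kG(B))$.
\end{lemma}
\begin{proof}
All characters of $B$ have height zero \cite{KM}. Here $\cG$ acts through $\langle\sigma\rangle$, so by Brauer's permutation lemma $\kG(B)$ is the number of $\sigma$-fixed columns of the generalized decomposition matrix. The inertial quotient $E$ is a $p'$-group, so these are the columns of the subsections $(u,b_u)$ with $u^p=1$. Hence $\kG(B)=\sum l(b_u)$, where $u$ runs over representatives of the $E$-orbits of such elements of $D$.

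By \cite{OAI}, the number $l(b)$ of irreducible Brauer characters of a block $b$ is the number of classes of $b$-weights. For abelian defect groups this says that $l(b)$ is unchanged on passing to the Brauer correspondent. Applying this to each $b_u$ shows that $\kG(B)$ is unchanged as well. Now use Lemma \ref{local}.
\end{proof}

We now fix notation for the rest of this section and for Sections 3 and 4. Let $L$ be quasisimple with $p\nmid|Z(L)|$. By coprimality, each $p$-subgroup of $\Out(L)$ determines a unique extension $X$ of $L$ with $C_X(L)=Z(L)$ and with $X/L$ the given subgroup. Fix such an $X$, an $X$-invariant block $b$ of $L$, and a defect group $D$ of the block of $X$ covering $b$. Put $Q=D\cap L$. Define $r$ by
\[p^r=|Q:\Phi(Q)[Q,D]|,\]
and let $m$ be the number of $\Aut(L)$-orbits on $\Irr(L)$ that contain an $X$-good member of $\Irr_0(b)$.

\begin{lemma}\label{two}
If $b$ is not nilpotent, then $m\ge2$.
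\end{lemma}
\begin{proof}
The $p'$-elements of $X$ lie in $L$. So the block of $X$ covering $b$ is not nilpotent, and its hyperfocal subgroup lies in $Q$. Tate's theorem for fusion systems \cite{DGPS} says that a saturated fusion system on $D$ with focal subgroup contained in $\Phi(D)$ is nilpotent. Hence $Q\not\le\Phi(D)$.

By Lemma \ref{normal}(b), some $\theta\in\Irr_0(b)$ is good for the extension given by a Sylow $p$-subgroup of $\Out(L)_b$. Its $\Out(L)_b$-orbit has $p'$-length, so $X$ fixes a $p'$-number of its members. Each of these is $X$-good, by Sylow's theorem in its stabilizer. They have equal degrees, so Lemma \ref{pairing}(a) provides an $X$-good character of height zero outside this orbit.
\end{proof}

\begin{theorem}\label{simple}
There is a nondecreasing function $h$, independent of $p$, such that $r\le h(m)$, and such that $p\le h(m)$ whenever $Q$ is nonabelian.
\end{theorem}

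In proving this we may assume that $Q\ne1$, and we may discard finitely many simple groups $L/Z(L)$. We discard the sporadic groups, the groups with exceptional multiplier, and the Tits group and other small derived groups of Lie type. By inflation we may also take $L$ to be the largest covering group with centre of $p'$-order.

\begin{proposition}\label{initial}
Theorem \ref{simple} holds if $L/Z(L)$ is alternating, or is of Lie type and rank at most $8$ in characteristic different from $p$.
\end{proposition}
\begin{proof}
In the alternating case, $X=L$, or $p=2$ and $X$ is a symmetric group. All characters of $X$ are almost $p$-rational: their irrationalities are generated by square roots of integers, and have odd conductor when $p=2$. So the block of $X$ has at most $2m$ characters of height zero. The Alperin--McKay equality holds for this block by \cite{MO} for odd $p$ and by \cite{Ruh} for $p=2$. Lemma \ref{local} therefore bounds $|D:\Phi(D)|$. As $|D:Q|\le2$, both $r$ and $p$ are bounded.

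In the second case, a $p$-subgroup of the algebraic group normalizes a maximal torus. So $Q$ has bounded sectional rank, and it is abelian unless $p$ divides the order of the Weyl group.
\end{proof}

\section{Groups of Lie type and the generation of their defect groups}

\textbf{Our setting:} Let $\mathbf G$ be simple and simply connected in characteristic $\ell$, with a Steinberg map $F$. Let $G=\mathbf G^F$ and $L=G/Z(G)_p$. We write $E$ for the standard group of field and graph automorphisms and $F_\ell$ for the standard Frobenius map. \emph{Bounded} means bounded in terms of $m$ alone.

\begin{proposition}\label{defining}
Theorem \ref{simple} holds if $\ell=p$.
\end{proposition}
\begin{proof}
Here $L=G$, and after conjugation $X=G\rtimes Y$ with $Y\le E$. By \cite{Hum}, $b$ consists of the characters of positive defect over some $\zeta\in\Irr(Z(G))$. We may take $D=U\rtimes Y$, where $Q=U$ is the standard Sylow $p$-subgroup. Write $N_G(U)=UT$.

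By \cite[Theorem A]{RS}, there is a $\cG$-equivariant bijection between the characters of $p'$-degree of $G$ and of $UT$. Since $U/U'$ is elementary abelian, all these characters are $\cG$-fixed. As $G$ is perfect, each $Y$-fixed one is $X$-good \cite[Corollary 6.4]{Nav18}. By \cite{Spa}, there is also an $\Aut(G)_U$-equivariant bijection between these sets that preserves central characters. Thus $m$ is the number of $\Aut(G)_U$-orbits containing a $Y$-fixed member of $\Irr_{p'}(UT|\zeta)$.

Suppose that the rank exceeds $8$. Let $J$ be a $Y$-stable set of $F$-orbits of simple roots. The number of linear characters of $U$ supported on exactly the root subgroups in $J$ is prime to $p$, so $Y$ fixes one, say $\lambda$. Likewise $Y$ fixes a member of $\Irr(UT|\lambda\times\zeta)$. The number $|J|$ is an invariant of the orbit of this character. So the rank, and hence $|Z(G)|$, is bounded in all cases.

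Put $d=|E:Y|$. The torus $T$ is a product of multiplicative groups of fields of degree at least $|E|/6$ over $\mathbb F_p$. These factors are permuted by $E$, and their stabilizers act by field automorphisms. So $|C_T(Y)|\ge p^{\lceil d/6\rceil}-1$. By coprime action, $Y$ fixes $|C_{T/Z(G)}(Y)|$ characters of $T$ over $\zeta$, and their orbits have length at most $d$. Therefore
\[m\ge\frac{p^{\lceil d/6\rceil}-1}{d\,|Z(G)|},\]
which bounds $p$ and $d$.

Finally let $Y_1=Y\cap\langle F_p\rangle$. The root subgroups give a $Y_1$-stable series of $U$ of bounded length. Each factor embeds, as a $Y_1$-module, in the additive group of a field in which $Y_1$ has fixed field of degree at most $d$. Invariants and coinvariants of a cyclic group have equal dimension, so $r$ is bounded.
\end{proof}

From now until the end of Section 4, $\ell\ne p$ and $G$ is classical of rank greater than $8$, defined over $\mathbb F_q$. We treat type $B$ in characteristic $2$ as type $C$, and write $\GL_n(-y)$ for $\operatorname{GU}_n(y)$. Choose a regular embedding $\mathbf G\le\tbG$ to which $E$ extends, with $\tG=\GL_n(\epsilon q)$ in type $A$ (see \cite[Section 2]{MS}). Let $Y$ be the image of $X/L$ in $E$, and put $\tX=\tG\rtimes Y$ and $Z=Z(\tG)_p$.

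The preimage of $X/Z(L)$ in $\tX/Z$ contains $L$. A Sylow $p$-subgroup of its quotient by $L$ gives a copy of $X$, so we regard $X$ as a subgroup of $\tX/Z$.

The Brauer homomorphism $\Br_D$ is nonzero on the sum of the blocks of $\tG/Z$ covering $b$. It is therefore nonzero on a $D$-stable one, which we inflate to a block $\tb$ of $\tG$. Then the block of $\tX$ covering $\tb$ has a defect group $\tD$ with $D\le\tD/Z$. The group $\tQ=\tD\cap\tG$ is a defect group of $\tb$, and
\[\tD/Z=(\tQ/Z)D,\qquad(\tQ/Z)\cap L=Q.\]
By the same argument we may fix a $\tD$-stable maximal $\tb$-Brauer pair $(\tQ,\tb_Q)$.

Call $\chi\in\Irr_0(\tb)$ \emph{admissible} if $Z\le\ker\chi$ and $\chi$ is $\tX$-good.

\begin{lemma}\label{descend}
Every admissible character lies over an $X$-good member of $\Irr_0(b)$.
\end{lemma}
\begin{proof}
Put $\widehat G=\tG/Z$. Write a $\cG$-fixed extension of the character to $\tX/Z$ as induced from its Fong--Reynolds correspondent $\xi$ on the stabilizer of $b$. Since $\widehat G/L$ is abelian, $|\tQ/Z|=|Q||\widehat G_b:L|_p$. Hence $\xi(1)_p=|L:Q|_p$. Apply Lemma \ref{fixed}(a) to $\xi_X$, and restrict to $L$.
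\end{proof}

\begin{lemma}\label{split}
If $p$ is odd, then $\tQ$ has a complement in $\tD$.
\end{lemma}
\begin{proof}
Here $Y$ is generated by a Frobenius map $F_0$ with $F_0^{|Y|}=F$. Let $g$ be a defect element with $\tD\in\Syl_p(C_{\tX}(g))$, and let $\mathbf C=C_{\tbG}(g)$. As $\tbG$ is classical with connected centre, $\mathbf C/\mathbf C^\circ$ is a $2$-group.

Choose $yF_0\in\tD$ with $y\in\tG$, and regard it as an element $\varphi$ of $\tbG\rtimes\langle F_0\rangle$, where $F_0$ now has infinite order. Then $\varphi^{|Y|}=uF$ with $u\in\tQ\le\mathbf C^\circ$. By Lang's theorem, $F=c^{-1}\varphi^{|Y|}c$ for some $c\in\mathbf C^\circ$. So $c^{-1}\varphi c$ commutes with $F$ and with $g$. It gives an element of $C_{\tX}(g)$ of order $|Y|$ that generates $\tX/\tG$. A conjugate of this element lies in $\tD$.
\end{proof}

Let $V$ be the natural module and $I$ its full isometry group, with $I=\tG$ in type $A$. Let $\Omega$ be the image of $G$ in $I$. The kernel of $G\to\Omega$ has order at most $2$, and $I/\Omega$ is cyclic or a Klein four group. Let $P_0$ be the image of $\tQ\cap G$ in $\Omega$.

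We choose $g\in I$ and a $D$-stable $P\in\Syl_p(C_I(g))$ with $P\cap\Omega=P_0$. In type $A$, take $P=\tQ$ and let $g$ be a defect element of the block of $\tX$. In the other types, lift a defect element of the block of $X$ to a $p$-regular element of $G$, and let $g$ be its image. The number of Sylow subgroups of $C_I(g)$ containing $P_0$ is prime to $p$, so one of them is $D$-stable. Put $A=\{z\in Z(P):z^p=1\}$.

\begin{lemma}\label{towers}
There are decompositions $V=V_0\oplus\dots\oplus V_n$ and $P=P_1\times\dots\times P_n$, where $P_i$ acts on $V_i$ alone and $D$ permutes the $P_i$. Each $P_i$ has the form $R_i\wr C_p\wr\dots\wr C_p$, with $c_i\ge0$ copies of $C_p$. Moreover:
\begin{enumerate}
\item[(a)] If $p$ is odd, then $C_I(A)=I(V_0)\times\prod_i\GL_{n_i}(x)$ for some $x=\pm q^j\equiv1\pmod p$. Each $R_i$ is cyclic, and $P_i$ is a Sylow subgroup of a subgroup $\GL_{p^{c_i}}(x^{a_i})$ of $\GL_{n_i}(x)$.
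\item[(b)] If $p=2$, then $V_0=0$, each $R_i$ is metacyclic, and $A$ is generated by the maps $-1_{V_i}$.
\item[(c)] If $D$ has $o$ orbits on the $P_i$, then $r\le3(o+10)\max_i p^{c_i}+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V_0=C_V(A)$. Let the other $V_i$ be the remaining homogeneous components for $A$, each combined with its dual when there is a form. Then $C_I(A)$ is the product displayed in (a), or is $\prod I(V_i)$ if $p=2$. It contains both $g$ and $P$. So $P$ is a direct product of Sylow subgroups of the centralizers of the components of $g$.

The definition of $A$ forces the factor on $V_0$ to be trivial and every other factor to have cyclic centre. Each of the latter centralizers is an $\ell$-group extended by a product of classical groups, and these are of the form $\GL_k(x^a)$ when $p$ is odd. By \cite{Weir,CF}, its Sylow subgroups are direct products of iterated wreath products of the stated form. A cyclic centre allows only one such factor. This proves everything but (c).

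For (c), note that $P_i$ has sectional rank at most $3p^{c_i}$. The group $D/Q\le\Out(L)$ is generated by the images of four elements $y_1,\dots,y_4$. Choose a product $R$ of at most two of the $P_i$ with $P=P_0R$. Let $P^*$ be the product of $R$, the four groups $R^{y_k}$, and one $P_i$ from each orbit. It involves at most $o+10$ factors.

Let $N$ be generated by the $D$-conjugates of $P_0\cap P^*$. Then $N$ contains each $P_0\cap P_i$, and hence $P'$. Also $P^*=(P_0\cap P^*)R\le NR$. So $NR$ is $D$-stable and contains a factor from each orbit. Thus $NR=P$, and $P_0=N(P_0\cap R)=N$. Therefore $P_0\cap P^*$ maps onto $P_0/\Phi(P_0)[P_0,D]$. The kernel of $G\to\Omega$ adds at most one generator.
\end{proof}

\section{Characters of classical groups}

By Lemma \ref{towers}(c), we must bound $o$ and the numbers $p^{c_i}$. We first recall the facts we need; \cite{GM,CE04} are general references. Let $\mathbf H$ be an $F$-stable Levi subgroup of $\tbG$, possibly $\tbG$ itself, and let $H=\mathbf H^F$.

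The irreducible characters of $H$ are the $\chi_{y,\mu}$, where $y\in H^*$ is semisimple and $\mu$ is a unipotent character of $C=C_{H^*}(y)$. The degree is $|H^*:C|_{\ell'}\mu(1)$. For classical types these characters are determined by the rule
\[[\chi_{y,\mu},R_{\mathbf T}^{\mathbf H}(\theta)]=\pm[\mu,R_{\mathbf T^*}^{\mathbf C}(1)]\]
for $(\mathbf T,\theta)$ dual to $(\mathbf T^*,y)$ \cite[Theorem 15.8]{CE04}. So the parametrization is equivariant for automorphisms, and $\chi_{y,\mu}$ is $\cG$-fixed if the $p$-part $y_p$ has order at most $p$. Lusztig induction is independent of the parabolic subgroup and commutes with the parametrization \cite[Theorem 4.7.2]{GM}. It also commutes with restriction to $p$-regular elements. If $y_p\in[\tbG^*,\tbG^*]$, then $Z\le\ker\chi_{y,\mu}$. We say that $\chi_{y,\mu}$ lies in a \emph{$p'$-series} if $y_p=1$.

We use the following results on blocks.
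\begin{enumerate}
\item[(B1)] For odd $p$, the characters of a block of $H$ that lie in a $p'$-series form a basic set \cite{GH}.
\item[(B2)] Let $p$ be odd, let $e$ be the order of $q$ modulo $p$, and let $\beta$ be a block of an $e$-split Levi subgroup $M$ of $H$. The constituents of $R_{\mathbf M}^{\mathbf H}(\xi)$, for all $\xi\in\Irr(\beta)$ in a $p'$-series, lie in one block. This block is $\beta^H$ if $\mathbf M=C_{\mathbf H}(Z(M)_p)$ \cite[Theorem 2.5]{CE99}.
\item[(B3)] For $p=2$, there is $s\in\tG^*$ of odd order such that $\tb$ consists of all $\chi_{st,\mu}$ with $t$ a $2$-element centralizing $s$. The defect groups of $\tb$ are Sylow subgroups of a Levi subgroup dual to $C_{\tG^*}(s)$ (\cite[Theorem 21.14]{CE04} and \cite{BDR}).
\item[(B4)] Let $z\in\tG$ be a $p$-element. If $(z,\beta)$ is a subsection of $\tb$, then the semisimple $p'$-label of $\beta$ gives that of $\tb$ when both are viewed in the dual of a common maximal torus \cite[Th\'eor\`eme 3.2]{BM}.
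\end{enumerate}
We also use Macdonald's formula \cite{Mac}. It shows that $S_w$ has at least $p^c$ characters of $p'$-degree if $p^c\le w$.

Suppose that two characters of $\tG$ have $\Aut(L)$-conjugate constituents on $G$. Then they differ by an element of $E$ and a linear character. So two invariants of $\chi_{y,\mu}$ separate the orbits counted by $m$. The first is the multiset of partitions and symbols that label $\mu$. The second is the codimension of the largest eigenspace of $y_p$ on the natural module $W$ of the dual group.

\begin{lemma}\label{support}
Let $W=W_0\oplus W_1\oplus\dots\oplus W_k$ with $W_i\ne0$ for $i\ge1$. Let $\mathcal T$ be a group of $p$-elements of $[\tbG^*,\tbG^*]^F$, each of which is $y_p$ for some admissible $\chi_{y,\mu}$. Assume that each $t\in\mathcal T$ is trivial on $W_0$, and acts on each $W_i$ either trivially or without nonzero fixed vectors. Assume also that any five of $W_1,\dots,W_k$ contain the support of some $t\in\mathcal T$ acting nontrivially on $W$. Then $m\ge\lfloor(k-1)/10\rfloor$.
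\end{lemma}
\begin{proof}
The $\lfloor(k-1)/2\rfloor$ smallest of $W_1,\dots,W_k$ span less than half of $W$. Grouping them in fives gives elements $t_1,t_2,\dots$ with disjoint supports. The largest eigenspace of $t_1\cdots t_j$ is its fixed space, and its codimension increases strictly with $j$. Now use Lemma \ref{descend}.
\end{proof}

\begin{proposition}\label{odd}
Theorem \ref{simple} holds for classical groups if $p$ is odd.
\end{proposition}
\begin{proof}
We regard $A$ as a subgroup of $Z(\tQ)$. Let $A_1\le A$ be $\tD$-stable. Then $\mathbf M=C_{\tbG}(A_1)$ is an $e$-split Levi subgroup normalized by $\tD$. Let $\beta$ be the block of $M$ with $(A_1,\beta)\le(\tQ,\tb_Q)$. It is $\tD$-stable, has defect group $\tQ$, and induces to $\tb$.

By Lemma \ref{normal}(b), $\beta$ has a $\tD$-fixed character of height zero. Expand its restriction to $p$-regular elements in the basic set (B1), and apply Lemma \ref{fixed}(a). This gives a $\tD$-fixed $\xi\in\Irr_0(\beta)$ in a $p'$-series.

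Take any such $\xi$. Let $t\in Z(M^*)\cap[\tbG^*,\tbG^*]$ satisfy $t^p=1$, and suppose that the associated linear character $\widehat t$ of $M$ is $\tD$-fixed. We claim that
\begin{equation}\label{claim}
R_{\mathbf M}^{\tbG}(\widehat t\,\xi)\ \text{ has an admissible constituent.}
\end{equation}
This virtual character is $\tD\times\cG$-fixed. On $p$-regular elements it agrees with $R_{\mathbf M}^{\tbG}(\xi)$, which lies in $\mathbb Z\Irr(\tb)$ by (B2). Restriction to $p$-regular elements respects blocks, so its $\tb$-component has degree $\pm|\tG:M|_{\ell'}\xi(1)$. The $p$-part of this number is $|\tG:\tQ|_p$. Now \eqref{claim} follows from Lemmas \ref{fixed}(a), \ref{split} and \ref{pairing}(b).

\emph{The number of orbits.} Take $A_1=A$. The centre of each dual factor $\GL_{n_i}(x)$ has a subgroup of order $p$, which acts without nonzero fixed vectors on the corresponding summand of $W$. The $p$-group $\tD$ permutes the associated groups of linear characters as it permutes the $P_i$. So each of the $o$ orbits supports a fixed element whose components are all nontrivial. Membership in $[\tbG^*,\tbG^*]$ imposes at most one linear condition, and only in type $A$. By \eqref{claim} and Lemma \ref{support}, $o$ is bounded.

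\emph{The length of the wreath products.} Consider the elements of $A$ that have one and the same set of nontrivial eigenvalues on all of $V_1,\dots,V_n$. Their number is $(p-1)k^{n-1}$ for some divisor $k$ of $p-1$. So $\tD$ fixes one of them, say $z$, and $C_I(z)=\GL_N(x)\times I(V_0)$. Take $A_1=\langle z\rangle$.

If $G$ has type $A$ and $p\mid q-\epsilon$, then $\mathbf M=\tbG$ and we put $t=1$. Otherwise let $t$ be a central element of order $p$ of the dual factor $\GL_N(x)$. In both cases $\widehat t$ is $\tD$-fixed and $C_{\tbG^*}(t)=\mathbf M^*$.

Write $\xi=\chi_{s,\mu}$. The part of $s$ in the factor $\GL_N(x)$ is defined up to scalars, and has centralizer $\prod_j\GL_{w_j}(x^{d_j})$. Accordingly $\mu=((\mu_j),\mu_0)$, where $\mu_j$ is a partition of $w_j$ and $\mu_0$ belongs to the remaining components. Consider the $e$-split Levi subgroup of $M$ obtained by replacing $\GL_N(x)$ with $\prod_j\GL_{d_j}(x)^{w_j}$, and its character with label $(s,\mu_0)$. Its Lusztig induction contains $\chi_{s,((\nu_j),\mu_0)}$ with multiplicity $\pm\prod_j\nu_j(1)$, for every tuple $(\nu_j)$. Here $\nu_j(1)$ is the degree for the symmetric group. By (B2), all these characters lie in $\beta$.

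As $x\equiv1\pmod p$, the hook formula shows that the unipotent character $\nu_j$ has degree with $p$-part $\nu_j(1)_p$. Let $w=\max w_j$, and let $p^c\le w<p^{c+1}$. For a partition $\nu$ of $w$ of $p'$-degree, take $\nu_j=\nu$ when $w_j=w$ and $\nu_j=(w_j)$ otherwise. The resulting character $\xi_\nu$ has height zero, since $\xi_\nu(1)_p\le\xi(1)_p$. It is $\tD$-fixed, since $\xi$ is and the choice depends only on the $w_j$.

Now $\pm R_{\mathbf M}^{\tbG}(\widehat t\,\xi_\nu)$ is the irreducible character with label $(st,((\nu_j),\mu_0))$. It is admissible by \eqref{claim}. Different $\nu$ give different multisets of labels, so $p^c\le m$.

The intersection of $\tQ$ with $\SL_N(x)\nor M$ is a defect group of a block covered by $\beta$. That block is covered by a block of $\GL_N(x)$ whose defect groups are Sylow subgroups of $\prod_j\GL_{w_j}(x^{d_j})$, by \cite{FS}. So the intersection has derived length at most $c+1$. It contains a Sylow subgroup of $\SL_{p^{c_i}}(x^{a_i})$, which has derived length at least $c_i$ and is nonabelian if $c_i\ge1$.

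If $c=0$, then every $c_i$ is zero and $Q$ is abelian. If $c\ge1$, then $p\le m$ and $p^{c_i}\le p^{c+1}\le m^2$. Lemma \ref{towers}(c) completes the proof.
\end{proof}

\begin{proposition}\label{even}
Theorem \ref{simple} holds for classical groups if $p=2$.
\end{proposition}
\begin{proof}
Let $s$ be as in (B3), and put $\mathbf C=C_{\tbG^*}(s)$. The class of $s$ is $Y$-stable.

We obtain extensions from Gelfand--Graev characters, as in \cite{Spa}. Let $\mathbf H$ be a $Y$-stable standard Levi subgroup. Its Gelfand--Graev character is induced from an $\ell$-subgroup, using a linear character that can be chosen $Y$-fixed. Extending this linear character trivially to $Y$ and inducing gives a $\cG$-fixed extension to $HY$. The Gelfand--Graev character contains exactly one member of each Lusztig series, the \emph{regular} one, with multiplicity one. By Lemma \ref{fixed}(b), every $Y\times\cG$-fixed regular character of $H$ is $HY$-good.

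\emph{Step 1. If $\mu(1)$ is odd and $\chi_{s,\mu}$ is $Y$-fixed, then $\chi_{s,\mu}$ is admissible.} Choose an $F$-stable Borel subgroup of $\mathbf C$ and an $F$-stable maximal torus $\mathbf T^*$ in it. Let $\eta$ be the sum of the positive coroots of $\mathbf C$. It determines an $F$-stable parabolic subgroup of $\tbG^*$, with Levi subgroup $\mathbf H^*=C_{\tbG^*}(\eta)$. We have $C_{\mathbf H^*}(s)=\mathbf T^*$.

The triple formed by $s$, this parabolic subgroup and $\mathbf H^*$ is determined up to $\tG^*$-conjugacy by the class of $s$. After conjugation the parabolic subgroup is standard. It follows that it is $Y$-stable, as are $\mathbf H^*$ and the $H^*$-class of $s$. The series of $s$ in the dual Levi subgroup $H$ has a single member $\lambda$, which is therefore $HY$-good. Inflating an extension of $\lambda$ to the parabolic subgroup extended by $Y$, and inducing, gives a $\cG$-fixed extension of $R_{\mathbf H}^{\tbG}(\lambda)$ to $\tX$.

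The multiplicity of $\chi_{s,\mu}$ in $R_{\mathbf H}^{\tbG}(\lambda)$ is $[\mu,R_{\mathbf T^*}^{\mathbf C}(1)]=[\mu_U,1_U]$, where $U\in\Syl_\ell(C)$. Unipotent characters of classical groups are real, and $|U|$ is odd. Pairing the nontrivial characters of $U$ with their complex conjugates gives the well-known congruence
\begin{equation}\label{parity}
[\mu,R_{\mathbf T^*}^{\mathbf C}(1)]\equiv\mu(1)\pmod2.
\end{equation}
So Lemma \ref{fixed}(b) applies. The height is zero by (B3), which proves Step 1.

\emph{Step 2. The largest rank $w$ of a simple component of $\mathbf C$ is bounded.} Assume that $w\ge5$, and fix a component of rank $w$. In type $A$, linear or unitary, each partition of $w+1$ of odd degree labels a unipotent character of odd degree. In the other types, let $\nu$ be a partition of odd degree of $w$, or of $w-1$ in twisted type $D$. The principal series character labelled by $(\nu,\emptyset)$ has odd degree by \eqref{parity}.

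All these characters are fixed by the automorphisms of their component \cite[Theorem 2.5]{Mal}. Put the same character on every component of the chosen type, and the trivial character on the others. Then $\chi_{s,\mu}$ is $Y$-fixed, and so it is admissible. Macdonald's formula gives $m\ge(w-1)/2$.

By (B3), the derived length of $\tQ$ is now bounded. The group $P_i'\le P_0$ has derived length at least $c_i$, so the $c_i$ are bounded. It remains to bound $o$.

Let $\mathfrak s$ be the multiset of eigenvalues on $W$ of the isometry of odd order that corresponds to $s$; in type $A$ we use $s$ itself. Its multiplicities are bounded by Step 2. The map $F_\ell$ acts on eigenvalues by $\omega\mapsto\omega^\ell$. The graph automorphism acts by inversion in type $A$ and trivially in type $D$. Let $\overline Y$ be the group generated by the actions of $Y$ and $F$, together with inversion outside type $A$. Let $k$ be the number of $\overline Y$-orbits on the eigenvalues different from $1$.

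\emph{Step 3. The number $k$ is bounded.} Let $W_1,\dots,W_k$ be the corresponding sums of eigenspaces. For $J\subseteq\{1,\dots,k\}$, let $t_J$ act as $-1$ on the $W_i$ with $i\in J$, and as $1$ on the other eigenspaces. Choose two generators of $Y$, and adjust their duals by inner automorphisms so that they fix $s$. These two maps and $F$ fix every $t_J$.

We ask that $t_J$ lift to an element $t\in[\tbG^*,\tbG^*]$ with $t^2=1$, fixed by these three maps. In type $A$ this is the condition $\det t_J=1$. In the other types the lifts lie in the abelian group $Z(\mathbf C)$, and the kernel of the lifting has order at most $2$. So in all cases we impose at most four linear conditions on $J\in\mathbb F_2^k$.

For such a $t$, the class of $st$ is $Y$-stable and its centralizer is $\mathbf C$. The regular character in its series is $Y\times\cG$-fixed and lies in $\Irr_0(\tb)$, so it is admissible. Lemma \ref{support} bounds $k$.

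\emph{Step 4. The number $o$ is bounded.} Let $z\in A$ act as $-1$ on the sum $V_-$ of some $D$-orbits of the $V_i$, and as $1$ on the other $V_i$. Suppose that $z\in\Omega$, and lift it to $\widetilde z\in\tQ\cap G$. The subgroup $\langle\widetilde z\rangle Z$ is $D$-stable. Hence so is the block $\beta$ of $C_{\tG}(\widetilde z)$ with $(\langle\widetilde z\rangle Z,\beta)\le(\tQ,\tb_Q)$.

The group $C_{\tbG}(\widetilde z)$ is connected, and has a classical factor for each eigenspace of $z$. By (B4), the part of the label of $\beta$ that belongs to $V_-$ is a submultiset of $\mathfrak s$ of cardinality $\dim V_-$. The group $D$ preserves this factor and acts on its labels through $Y$. So this submultiset is $\overline Y$-stable.

By Steps 2 and 3, the number of $\overline Y$-stable submultisets of $\mathfrak s$ is bounded. On the other hand, $I/\Omega$ has $2$-rank at most $2$, so any three orbits support some $1\ne z\in\Omega$ as above. Products of such elements with disjoint supports give at least $\lfloor o/3\rfloor$ values of $\dim V_-$. Thus $o$ is bounded, and Lemma \ref{towers}(c) completes the proof.
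\end{proof}

Theorem \ref{simple} now follows from Propositions \ref{initial}, \ref{defining}, \ref{odd} and \ref{even}.

\section{Theorem A for arbitrary finite groups}

\begin{proof}[Proof of Theorem A]
We construct $f(k)$ so that the bound holds whenever $\kG(B)\le k$. Lemma \ref{induce} gives $\kG(B)\ge1$, so we may start with $f(0)=1$. Assume that $f(k-1)$ has been constructed. Let $B$ be a block of $G$ with $\kG(B)\le k$, and put $Z=O_{p'}(Z(G))$.

We show that one of two things happens. Either $|D:\Phi(D)|$ is bounded in terms of $k$ and $f(k-1)$, or there is another block with the same value of $|D:\Phi(D)|$, with $\kG\le k$, and with a smaller value of $|G:Z|$. Induction on $|G:Z|$ then finishes the proof.

We may assume that $Z<G$. If $O_p(G)\ne1$, choose a minimal normal $p$-subgroup $U$ and put $N=ZU$. Otherwise let $N/Z$ be any minimal normal subgroup of $G/Z$. Let $b$ be a block of $N$ covered by $B$. The Fong--Reynolds correspondence preserves defect groups and heights and commutes with $\cG$. So we may assume that $b$ is $G$-invariant. Put $Q=D\cap N$.

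\emph{Case 1: $N=ZU$.} Apply Lemma \ref{normal}(c) to the character of $b$ that is trivial on $U$. If $U\le\Phi(D)$, then $\widehat B$ is the required block. Otherwise Lemma \ref{induce} gives a member of $\IG(B)$ whose kernel does not contain $U$. Then $\kG(\widehat B)\le k-1$, so $|D:U\Phi(D)|\le f(k-1)$. Lemma \ref{psubgroup} gives the bound.

\emph{Case 2: $O_p(G)=1$ and $b$ is nilpotent.} By K\"ulshammer and Puig \cite{KP}, $B$ is Morita equivalent to a block with defect group isomorphic to $D$. That block belongs to a central $p'$-extension of a group of order $|Q||G:N|<|G:Z|$. The equivalence holds over any complete discrete valuation ring with residue field $\overline{\mathbb F}_p$, and in particular over the Witt vectors. This ring is unramified, so the resulting bijection of characters commutes with $\cG$. It also preserves heights. This gives the required block.

\emph{Case 3: $O_p(G)=1$ and $b$ is not nilpotent.} Then $N=ZL_1\cdots L_n$ is a central product, where the $L_i$ are $G$-conjugate quasisimple groups with $Z(L_i)\le Z$. The block $b$ covers non-nilpotent blocks $b_i$ of the $L_i$, with defect groups $Q_i=D\cap L_i$, and $Q=\prod Q_i$.

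Let $J$ be a set of representatives for the $D$-orbits on the indices. For $j\in J$ put $D_j=N_D(L_j)$ and
\[X_j=L_jD_j/O_p(C_{L_jD_j}(L_j)).\]
Since $\Br_D(b)\ne0$, we have $\Br_{D_j}(b_j)\ne0$. Comparing orders, the image of $D_j$ is a defect group of the block of $X_j$ covering $b_j$. Let $r_j$ and $m_j$ be the invariants of Theorem \ref{simple} for this block. Lemma \ref{two} gives $m_j\ge2$.

Choose an $X_j$-good $\theta_j\in\Irr_0(b_j)$ for each $j\in J$. Their $D$-conjugates, together with the character of $Z$ under $b$, define $\theta\in\Irr_0(b)$. We claim that $\theta$ is $DN$-good.

Let $\widetilde N=Z\times L_1\times\dots\times L_n$ be the external direct product. Inflate a $\cG$-fixed extension of $\theta_j$ along the natural map $\widetilde N\rtimes D_j\to X_j$, and tensor induce it to $\widetilde N\rtimes D$. Multiply these characters together and by the character of $Z$. The product is a $\cG$-fixed extension of the inflation of $\theta$. The kernel of $\widetilde N\rtimes D\to DN$ is generated by the kernel of $\widetilde N\to N$ and by the elements $(u^{-1},u)$ with $u\in Q_i$. The former lies in the kernel of $\theta$. The latter, and all their conjugates, map trivially to each $X_j$. So the extension descends to $DN$, as claimed.

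By Lemma \ref{normal}(a), each such $\theta$ lies under a member of $\IG(B)$. Identify the $L_i$ with $L_1$ by conjugation. The multiset of $\Aut(L_1)$-orbits of the components of $\theta$ is an invariant of the $G$-orbit of $\theta$. In a free abelian group, a sum of finite sets of sizes $m_j$ has at least $1+\sum(m_j-1)$ elements. Hence
\[k\ge1+\sum_{j\in J}(m_j-1).\]
In particular $|J|<k$ and $m_j\le k$.

Moreover, at least two $G$-orbits on $\Irr(N)$ occur under $\IG(B)$. So Lemma \ref{normal}(b) and (c) give a block $\widehat B$ with $\kG(\widehat B)\le k-1$, whence $|D:Q\Phi(D)|\le f(k-1)$. The group $Q\Phi(D)/\Phi(D)$ is generated by the images of the $Q_j$ with $j\in J$. The image of $Q_j$ has order at most $p^{r_j}$. By Theorem \ref{simple},
\[|D:\Phi(D)|\le f(k-1)\,p^{\,k\,h(k)}.\]

It remains to remove the dependence on $p$, and we may assume that $p$ is odd. If $Q<D$, then $p\le f(k-1)$. If $Q$ is nonabelian, then $p\le h(k)$. In the remaining case $D=Q$ is abelian, and Lemma \ref{abelian} gives $|D:\Phi(D)|\le f_0(k)$.
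\end{proof}

\end{document}
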